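\documentclass[12pt]{amsart}
\usepackage[english]{babel}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[left=3cm,right=3cm,top=2.5cm,bottom=2.5cm]{geometry}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{obs}[lemma]{Observation}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\title[Dynamics of the characteristic foliation]{On the Dynamics of the Characteristic Foliation on a Hypersurface of Large Degree in a Holomorphic Symplectic Manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

\begin{definition}
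Let $X$ be a complex manifold of dimension $2n$ with a holomorphic symplectic form $\omega$. The \emph{characteristic foliation} $\F$ of a smooth hypersurface $D\subset X$ is the foliation in curves tangent to the kernel of $\omega|_D$.
\end{definition}

If $F=0$ is a local equation of $D$, the leaves are the complex trajectories of the Hamiltonian $F$ at energy zero. The form $\omega$ is symplectic on the transversals to $\F$ and is preserved by the holonomy. Hence $(\omega\wedge\bar\omega)^{n-1}$ defines an invariant transverse measure, the \emph{Liouville measure}. We always assume $n\ge2$.

The basic question is how large the leaves are. For a projective irreducible holomorphic symplectic $X$ it has been studied in the Zariski topology. Hwang and Viehweg \cite{HV} proved that $\F$ is not algebraic when $D$ is of general type, and Amerik and Campana \cite{AC} that it is algebraic only when $D$ is uniruled. Amerik and Guseva \cite{AG} showed for $n=2$ that if the closure of a general leaf is a surface, then this surface is a fiber of a Lagrangian fibration. Campana conjectured that the Zariski closure of a very general leaf is a rational curve, a Lagrangian torus or the whole of $D$, according to whether the Beauville--Bogomolov square of $D$ is negative, zero or positive. Abugaliev \cite{Ab1,Ab2} completed the proof of this conjecture (see the survey \cite{AH}), assuming in the isotropic case the SYZ conjecture, which is now proved in the preprints \cite{EM,OAI}.

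For an ample $D$ these results leave two questions open. First, they do not describe the special leaves. For instance, Abugaliev conjectures in \cite[Section 5]{Ab2} that $D$ contains no coisotropic subvariety other than itself, and he proves this for subvarieties of codimension two in $X$. Second, they give no information on the closure of a leaf in the classical topology, or on the invariant measures. The second question is the ergodic hypothesis for holomorphic Hamiltonian systems. We answer both for most hypersurfaces of large degree.

Let $L$ be an ample line bundle on $X$ with a Hermitian metric of positive curvature. The curvature form is a K\"ahler form on $X$, and the $L^2$-product on $H^0(X,L^k)$ defines a Fubini--Study probability measure on the linear system $|kL|$.

\begin{theorem}\label{main}
Let $X$ be a connected projective manifold of dimension $2n\ge4$ with a holomorphic symplectic form, and let $L$ be as above. There are subsets $U_k\subset|kL|$, open in the classical topology and of measure tending to $1$ as $k\to\infty$, such that every $D\in U_k$ is smooth and its characteristic foliation has the following properties.

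(i) Every leaf is dense in $D$ in the classical topology.

(ii) The multiples of the Liouville measure are the only invariant transverse Radon measures. In particular, a measurable union of leaves has zero or full volume.

(iii) Every germ of a symplectic biholomorphism between two transversals is, near its base point, a uniform limit of holonomy maps.

(iv) The top Lyapunov exponent is positive: from almost every point of $D$, the derivative of the holonomy grows exponentially along almost every Brownian path in the leaf.
\end{theorem}

\begin{corollary}\label{verygeneral}
For all large $k$ and a very general $D\in|kL|$, every leaf of $\F$ is Zariski dense in $D$. In particular $D$ contains no coisotropic subvariety of $X$ other than itself, so Abugaliev's conjecture holds for $D$.
\end{corollary}

The manifold $X$ need not be irreducible; it can be an abelian variety. When $X$ is simply connected, so is $D$. We thus obtain non-singular holomorphic foliations in curves with all leaves dense on simply connected projective manifolds of dimension $2n-1$, and we know of no earlier examples.

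One cannot take for $U_k$ the set of all smooth members. Suppose that $X$ has a symplectic involution whose fixed locus has a two-dimensional component $S$, as does the Hilbert square of a K3 surface with a Nikulin involution. Let $D$ be the preimage of a general very ample divisor on the quotient. Along $D\cap S$ the space $T_D$ contains $T_S^\perp$, so the components of $D\cap S$ are compact leaves. We do not know whether $U_k$ can be taken dense in $|kL|$, and our proof gives no rate of convergence.

For real Hamiltonians, KAM tori are a persistent obstruction to (i) and (ii); see \cite{MaMe}. Generic symplectomorphisms of $\CC^{2n}$, where infinitely many parameters are available, were studied by Forn\ae ss and Sibony \cite{FS}. The results closest to ours concern polynomial vector fields. They are the density and ergodicity theorems of Khudai-Verenov and Ilyashenko in the plane (see \cite{IY}), and the open sets of minimal foliations of $\mathbb{P}^N$ found by Loray and Rebelo \cite{LR}. Those proofs start from a contracting holonomy map at a singular point. A characteristic foliation has no singular points, and it has no contractions because its holonomy preserves volume.

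The proof is organized as follows. In Section 2 we find an open condition under which a symplectic pseudogroup is dense. Iterated commutators of maps close to the identity were used by Ghys \cite{Gh} and in \cite{LR}; in place of a contraction we use an infinite-dimensional form of the Solovay--Kitaev iteration \cite{DN}. In Section 3 we verify this condition on smoothings of a hypersurface containing a hyperplane. In Section 4 we show that the leaves of a random Hamiltonian on $\CC^{2n}$ can be followed in any prescribed direction, so that with positive probability all of them reach such a smoothing. Producing a local configuration with positive probability is the idea of the barrier method \cite{NS,GW,Gay}. The last section transfers the result to $X$.

\section{Symplectic pseudogroups and rich points}

Put $m=n-1$. Let $B_\rho\subset\CC^{2m}$ be the open ball of radius $\rho$ centered at $0$, and let $\omega_0=\sum du_j\wedge du_{m+j}$. The Hamiltonian field of a function $P$ is defined by $\iota_{\xi_P}\omega_0=dP$. We put $\{P,Q\}=\xi_PQ$, so that $[\xi_P,\xi_Q]=\xi_{\{P,Q\}}$. Denote by $\PP_d$ the compact set of polynomials $P$ of degree at most $d$ with $P(0)=0$ and $|P|\le1$ on $B_1$. Such a polynomial satisfies $|P(u)|\le\max(1,|u|)^d$.

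By a \emph{pseudogroup} we mean a set of holomorphic maps between open subsets of $\CC^{2m}$ which preserve $\omega_0$, closed under restriction, composition and inversion of injective elements.

\begin{definition}
A pseudogroup $\Gamma$ has the property $S(d,\delta,\eta,\rho)$ if for every $P\in\PP_d$ some $g\in\Gamma$ is defined near $\bar B_\rho$ and satisfies
$$|g-\id-\delta\xi_P|<\eta\delta\quad\text{on }\bar B_\rho.$$
It is \emph{$d$-rich} if it has the property $S(d,\delta,d^{-2},1)$ for some $\delta\in(0,4^{-d}]$.
\end{definition}

Our aim is to double $d$ at the cost of a small loss of radius. Taylor's formula and the Cauchy estimates give

\begin{obs}\label{calculus}
Let $g_i=\id+Z_i$, $1\le i\le N$, be holomorphic on $B_\rho$ and put $a=\sum_i\sup|Z_i|$. If $0<\theta<\rho$ and $a\le\theta/100$, then on $B_{\rho-\theta}$
\begin{align*}
g_1\circ\dots\circ g_N&=\id+\textstyle\sum Z_i+O(a^2/\theta),\\
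(g_1\circ g_2)^{-1}\circ g_2\circ g_1&=\id+[Z_1,Z_2]+O(a^3/\theta^2),
\end{align*}
with absolute constants. Here $g_1\circ g_2$ is inverted on $B_{\rho-\theta/4}$, where it is injective.
\end{obs}

\begin{lemma}\label{brackets}
There is a constant $C_1=C_1(m)$ such that for $d\ge2$ and $P\in\PP_{2d-2}$, the polynomial $d^{-C_1}P$ is a sum of at most $d^{C_1}$ brackets of two elements of $\PP_d$.
\end{lemma}

\begin{proof}
Each homogeneous component $P_j$ of $P$ is bounded by $1$ on $B_1$. The Szeg\H{o} formula reads
$$P_j(u)=N_j\int_{|\zeta|=1}P_j(\zeta)\langle u,\zeta\rangle^j\,d\zeta,\qquad N_j=\binom{j+2m-1}{2m-1},$$
where $d\zeta$ is the round probability measure. By Carath\'eodory's theorem, $P_j/N_j$ is a convex combination of at most $2N_j+1$ polynomials $c\,l^j$, where $|c|\le1$ and $l$ is a linear form of norm one. Given $l$, choose a linear form $l'$ of norm one with $\{l,l'\}=1$, and write $j=p+q-2$ with $1\le p,q\le d$. Then $c\,l^j=\{c\,l^p/p,\ l^{q-1}l'\}$.
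\end{proof}

\begin{lemma}\label{doubling}
Let $d$ be a sufficiently large multiple of $4$ and put $\rho=1-d^{-1/2}$. A $d$-rich pseudogroup is $2d$-rich in the coordinates $v=u/\rho$.
\end{lemma}

\begin{proof}
We write $O^*(x)$ for a quantity bounded by $d^Cx$, where $C$ depends only on $m$. We first improve the accuracy and then raise the degree.

Let $P\in\PP_d$, and let $g=\id+\delta Z$ be a corresponding element of $\Gamma$. Put
$$\widetilde P(u)=\int_0^1\omega_0(Z(tu),u)\,dt.$$
Then $|\widetilde P-P|\le d^{-2}$ on $B_1$. Since $g$ is symplectic, the differential of the form $\iota_Z\omega_0$ is $-\delta Z^*\omega_0$. The homotopy formula of the Poincar\'e lemma therefore gives $Z=\xi_{\widetilde P}+O^*(\delta)$ on $B_{1-1/d}$. Let $\pi$ be the truncation of the Taylor series at degree $d$. Each homogeneous component of $\widetilde P-P$ is bounded by $d^{-2}$ on $B_1$, so $2(P-\pi\widetilde P)\in\PP_d$.

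We can thus define $P_0=P$ and $P_{j+1}=2(P_j-\pi\widetilde P_j)$, with corresponding elements $g_j\in\Gamma$. We get
$$\sum_{j<d}2^{-j}\widetilde P_j=P-2^{-d}P_d+R,\qquad R=\sum_{j<d}2^{-j}(\widetilde P_j-\pi\widetilde P_j).$$
The function $R$ is bounded by $2$ on $B_1$ and vanishes to order $d+1$ at $0$. By the Schwarz lemma $|R(u)|\le2|u|^d$, so $\xi_R=O^*(\rho^d)$ on $\bar B_{\rho(1+4/d)}$. Put $\delta'=2^d\delta$; then $\delta'\le2^{-d}\le\rho^d$. By Observation \ref{calculus}, on the same ball
\begin{equation}\label{accurate}
g_0^{2^d}\circ g_1^{2^{d-1}}\circ\dots\circ g_{d-1}^2=\id+\delta'\xi_P+\delta'\,O^*(\rho^d).
\end{equation}
Now put $d_1=3d/4$. For $Q\in\PP_{d_1}$ the polynomial $P(u)=\rho^{d_1}Q(u/\rho)$ belongs to $\PP_d$. In the coordinates $v$ the map (\ref{accurate}) becomes $\id+\delta_1\xi_Q+\delta_1O^*(\rho^{d/4})$, where $\delta_1=\rho^{d_1-2}\delta'\le2^{-d}$. We use these coordinates from now on. In them $\Gamma$ has the property
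$$S\big(d_1,\ \delta_1,\ O^*(e^{-\sqrt d/4}),\ 1+4/d\big).$$

Suppose that $S(d',\eps,\eta,r+2/d)$ holds with $d/2\le d'\le2d$, $\eps\le2^{-d}$, $\eta\le1$ and $1\le r\le1+2/d$. The Hamiltonian fields of the elements of $\PP_{d'}$ are $O^*(1)$ on $B_{1+4/d}$. By Observation \ref{calculus}, the commutator of the maps attached to $Q,Q'\in\PP_{d'}$ is
$$\id+\eps^2\xi_{\{Q,Q'\}}+\eps^2O^*(\eta+\eps)\quad\text{on }B_{r+1/d}.$$
Composing such commutators as prescribed by Lemma \ref{brackets}, we obtain
$$S\big(2d'-2,\ (d')^{-C_1}\eps^2,\ O^*(\eta+\eps),\ r\big).$$
Two applications give $S(3d-6,\delta_2,O^*(e^{-\sqrt d/4}),1)$ with $\delta_2\le\delta_1^4\le4^{-2d}$. For large $d$ this implies that $\Gamma$ is $2d$-rich.
\end{proof}

Fix a multiple $d_0$ of $4$ so large that Lemma \ref{doubling} applies from $d_0$ on and that $\prod_{j\ge0}(1-(2^jd_0)^{-1/2})>1/2$. From now on \emph{rich} means $d_0$-rich.

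\begin{proposition}\label{flows}
Let $\Gamma$ be rich, $P$ a polynomial and $t\ge0$. Let $C$ be a compact set whose trajectories under $\xi_P$ stay in $B_{1/2}$ during the time $[0,t]$. Then $\exp(t\xi_P)$ is, on a neighbourhood of $C$, a uniform limit of elements of $\Gamma$.
\end{proposition}

\begin{proof}
Subtracting a constant and rescaling the time, we may assume $P\in\PP_d$ for some $d$. By Lemma \ref{doubling}, $\Gamma$ is $2^jd_0$-rich in coordinates $v=u/r_j$ with $1/2<r_j\le1$. Apply this to $P(r_jv)$. We get $g_j\in\Gamma$ and positive $\delta_j\to0$ such that $(g_j-\id)/\delta_j\to\xi_P$ uniformly on $B_{1/2}$. The iterates $g_j^{\lfloor t/\delta_j\rfloor}$ converge to $\exp(t\xi_P)$, as in Euler's method.
\end{proof}

Let now $Z$ be a smooth locally closed hypersurface in a symplectic manifold. A \emph{Darboux transversal} is a holomorphic embedding $\psi$ of a neighbourhood of $\bar B_2$ into $Z$, with image in a coordinate chart of the ambient manifold, such that $\psi^*\omega=c\,\omega_0$ for a constant $c>0$. Its holonomy pseudogroup consists of the holomorphic maps $g$ between open subsets of $B_2$ for which $\psi(u)$ is joined to $\psi(g(u))$ by a path in a leaf, depending continuously on $u$.

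\begin{definition}
A point of $Z$ is \emph{rich} if its leaf meets $\psi(B_{1/4})$ for some Darboux transversal $\psi$ whose holonomy pseudogroup is rich. For a holomorphic function $F$ we put $Z(F)=\{F=0,\ dF\ne0\}$, and we call a zero of $F$ rich if it is a rich point of $Z(F)$.
\end{definition}

The rich points form an open union of leaves.

\begin{lemma}\label{stable}
Let $C$ be a compact subset of a symplectic manifold. The holomorphic functions all of whose zeros in $C$ are rich form an open set for the topology of locally uniform convergence. The same is true for sections of a line bundle.
\end{lemma}

\begin{proof}
Let $F_j\to F$ and $p_j\to p$, where $F_j(p_j)=0$ and $p$ is a rich zero of $F$, with transversal $\psi$. It suffices to show that $p_j$ is rich for large $j$. The set $\PP_{d_0}$ is compact and the inequalities defining richness are strict, so finitely many holonomy maps are enough to satisfy them. The paths defining these maps near $\bar B_1$, the set $\psi(\bar B_2)$ and a path from $p$ to $\psi(B_{1/4})$ all lie in a compact subset of $Z(F)$. Near it $Z(F_j)$ converges to $Z(F)$, together with the foliation.

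Moving $\psi$ along a holomorphic field of directions transverse to $Z(F)$, we get maps $\psi_j\to\psi$ from a neighbourhood of $\bar B_2$ to $Z(F_j)$. By Moser's argument we can reparametrize them so that $\psi_j^*\omega=\psi^*\omega$ and still $\psi_j\to\psi$. By the continuous dependence of solutions of differential equations, each of our finitely many maps is a uniform limit near $\bar B_1$ of holonomy maps of $\psi_j$, and the leaf of $p_j$ meets $\psi_j(B_{1/4})$ for large $j$. The strict inequalities persist.
\end{proof}

\section{Holonomy of smoothings of a reducible hypersurface}

In this section and the next, $\omega$ is an arbitrary constant symplectic form on $\CC^{2n}$. We write $w=(w_1,w')$ for the coordinates and $\Pi$ for the hyperplane $\{w_1=0\}$.

\begin{proposition}\label{smoothing}
Let $b$ be an entire function with $db\ne0$ on $\{b=0\}$. Suppose that every leaf of $Z(b)$ meets $\Pi$ in infinitely many points and is not contained in $\Pi$. Then for every compact set $C$ disjoint from $\Pi$ there is a polynomial $g(w')$ such that, for all small $\eps>0$, all zeros of $w_1b-\eps g$ in $C$ are rich.
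\end{proposition}

Outside $\Pi$ the perturbed hypersurface is $Z_\eps=\{b=\eps g/w_1\}$. Let $V$ be the space of $d_0$-jets of functions of $2m$ variables, modulo constants, and put $N=\dim_{\mathbb R}V+4m$. Fix $p\in Z(b)\cap C$ and distinct points $q_1,\dots,q_N\in\Pi$ on the leaf $\ell$ of $p$.

By the Darboux theorem there are coordinates $(b,t,u)$ centered at $p$ in which $\omega=db\wedge dt+\omega_0$. The leaves of $Z(b)$ are given by $u=\mathrm{const}$, and $u$ is a system of Darboux coordinates on the transversal $Z_\eps\cap\{t=0\}$. Choose coordinates of the same kind at $q_j$, and let $a(t,u)$ be the restriction of $w_1$ to $Z(b)$ there. Take a small circle $|t|=r$ in $\ell$ such that $q_j$ is the only point of $\Pi$ in the closed disc it bounds. Join $p$ to this circle by a path in $\ell\setminus\Pi$. After a symplectic change of the coordinates $u$ at $q_j$, the holonomy of $Z(b)$ along the path is the identity. Define
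$$I_j(u)=\oint_{|t|=r}\frac{g}{a}\,dt .$$
These functions depend linearly on $g$, and they are defined on a neighbourhood $T$ of $u=0$ which does not depend on $g$. The next lemma is the classical Poincar\'e--Pontryagin formula.

\begin{lemma}\label{melnikov}
Consider the loop which follows the path, goes around the circle and returns. The holonomy of $Z_\eps$ along it is $h_j=\id+\eps\,\xi_{I_j}+O(\eps^2)$, locally uniformly on $T$.
\end{lemma}

\begin{proof}
Near the circle $Z_\eps$ is a graph $b=G(t,u)$, with $G=\eps g/a+O(\eps^2)$. On it $\omega=d_uG\wedge dt+\omega_0$, so the leaves are the solutions of $du/dt=\xi_{G(t,\cdot)}(u)$. This gives the formula for the circle. The holonomy along the path is $\id+O(\eps)$, and conjugation by it only changes the term $O(\eps^2)$.
\end{proof}

\begin{lemma}\label{residues}
The map sending a polynomial $g(w')$ to the $d_0$-jets of $I_1,\dots,I_N$ at $u=0$ is onto $V^N$.
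\end{lemma}

\begin{proof}
Let $\mathcal O_j$ be the local ring of $Z(b)$ at $q_j$. The map $\phi\mapsto\oint\phi\,dt/a$ from $\mathcal O_j$ to $\CC\{u\}$ is $\CC\{u\}$-linear and vanishes on the ideal $(a)$. It sends $\partial a/\partial t$ to $2\pi i$ times the order of $a(t,0)$ at $t=0$, which is a non-zero constant. It therefore induces a surjection
$$\mathcal O_j/\big((a)+(u)^{d_0+1}\big)\longrightarrow\CC\{u\}/(u)^{d_0+1}.$$
The ring on the left is a finite-dimensional quotient of the local ring of $\Pi$ at $q_j$. Since the $q_j$ are distinct, $\CC[w']$ maps onto the product of these $N$ rings.
\end{proof}

\begin{proof}[Proof of Proposition \ref{smoothing}]
Let $E$ be the space of polynomials in $w'$ of sufficiently large bounded degree. After shrinking $T$, the map $E\to V^N$ given by the jets at $u_0$ is surjective for every $u_0\in T$. The $N$-tuples which do not span $V$ over $\mathbb R$ form a real algebraic set of codimension $N-\dim_{\mathbb R}V+1=4m+1$, while $\dim_{\mathbb R}T=4m$. So for almost every $g\in E$ the jets of $I_1,\dots,I_N$ span $V$ over $\mathbb R$ at every point of $T$. This remains true if $E$ is enlarged. Cover $Z(b)\cap C$ by finitely many flow boxes, disjoint from $\Pi$, over such transversals $T$, and fix one polynomial $g$ which works for all of them.

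Let $u_0\in T$, and use the coordinates $v=(u-u_0)/\varrho$ with $\varrho>0$ small. For $P\in\PP_{d_0}$ there are real numbers $c_j=O(\varrho^{2-d_0})$ such that $\sum c_jI_j$ has, modulo constants, the same $d_0$-jet at $u_0$ as $\varrho^2P((u-u_0)/\varrho)$. In the coordinates $v$ the field $\sum c_j\xi_{I_j}$ has the Hamiltonian
$$\varrho^{-2}\sum c_jI_j(u_0+\varrho v)=\mathrm{const}+P(v)+O(\varrho)\quad\text{on }B_3,$$
uniformly in $P$. Fix $\varrho$ so small that this field is within $d_0^{-2}/2$ of $\xi_P$ on $B_2$. Put $n_j=\lfloor c_j/\sqrt\eps\rfloor$. By Lemma \ref{melnikov} and Observation \ref{calculus},
$$h_1^{n_1}\circ\dots\circ h_N^{n_N}=\id+\sqrt\eps\,\sum c_j\xi_{I_j}+O(\eps)$$
on $B_{3/2}$, uniformly in $P$. Hence for all small $\eps$ the transversal to $Z_\eps$ with coordinates $v$ has a rich pseudogroup, with $\delta=\sqrt\eps$.

It follows that each point of $Z(b)\cap C$ has a neighbourhood in $\CC^{2n}$ in which all points of $Z_\eps$ are rich, for all small $\eps$. Finitely many such neighbourhoods cover $Z(b)\cap C$, and they also cover $Z_\eps\cap C$ when $\eps$ is small.
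\end{proof}

\section{Geometry of the leaves of a random Hamiltonian}

We write $B(x,r)$ for the balls in $\CC^{2n}$ and $\xi_F$ for the Hamiltonian field of $F$ with respect to $\omega$. If $F$ is holomorphic on an open set $\Omega$, we call $K\subset Z(F)$ \emph{$F$-invariant} if it is a union of leaves and is closed in $\Omega$.

\begin{obs}\label{maximum}
Let $K$ be $F$-invariant, $x\in K$ and $\bar B(x,r)\subset\Omega$. If $\phi$ is holomorphic near $K\cap\bar B(x,r)$, there is a point $y\in K$ with $|y-x|=r$ and $|\phi(y)|\ge|\phi(x)|$. In particular, for $\Omega=\CC^{2n}$ a non-empty invariant set is unbounded.
\end{obs}

Indeed $|\phi|^2+\eps|w|^2$ is strictly subharmonic on the leaves. Its maximum on $K\cap\bar B(x,r)$ is thus attained on the sphere, and we let $\eps\to0$.

\begin{definition}
A holomorphic function $F$ on $B(0,3)$ is \emph{$\tau$-open} if the following holds for every $F$-invariant set $K$, every $x\in K\cap\bar B(0,1)$ and every linear form $\lambda$ of norm one: the set $\lambda(K\cap\bar B(x,1))$ contains the closed disc of radius $\tau$ centered at $\lambda(x)$.
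\end{definition}

Failure of this property will force the jets of $F$ to be almost degenerate at many points. Let $J$ be the space of $4n$-jets of functions at $0\in\CC^{2n}$, and let $j_yF\in J$ be the jet of $F(y+\cdot)$. Let $\Sigma\subset J$ be the set of jets for which some linear form $\lambda\ne0$ satisfies
\begin{equation}\label{degenerate}
(\xi_F^{\,j}\lambda)(0)=0,\qquad j=1,\dots,4n .
\end{equation}
This is a rank condition on the matrix $(\xi_F^{\,j}w_i)(0)$, so $\Sigma$ is an algebraic cone. The condition does not involve the constant term of $F$.

\begin{lemma}\label{codim}
The complex codimension of $\Sigma$ is at least $2n$.
\end{lemma}

\begin{proof}
The jets with $dF(0)=0$ have codimension $2n$. Consider the others, put $v=\xi_F(0)\ne0$ and fix $\lambda$. We have $\xi_F\lambda=\partial_eF$ for a constant vector $e\ne0$. Hence $(\xi_F^{\,j}\lambda)(0)$ is the sum of $\partial_v^{j-1}\partial_eF(0)$ and of terms involving only derivatives of order less than $j$. So each of the equations (\ref{degenerate}) imposes one new condition. Letting $\lambda$ vary in $\mathbb P^{2n-1}$, we get codimension at least $4n-(2n-1)$.
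\end{proof}

A \emph{Gaussian function} is a random holomorphic function $F=\sum a_iF_i$, where the $a_i$ are independent standard complex Gaussian variables and $\sum|F_i|^2$ is locally bounded. Its law is determined by its \emph{kernel} $\sum F_i(w)\overline{F_i(v)}$. We give the kernels the topology of locally uniform convergence. A kernel is \emph{non-degenerate} if the jets of $F$ of any order at any finite set of distinct points have a joint density. By polynomial interpolation, this is the case when the $F_i$ include non-zero multiples of all the monomials.

\begin{proposition}\label{open}
Let $\mathcal K$ be a compact set of non-degenerate kernels on $B(0,4)$ and let $A>0$. There are a neighbourhood of $\mathcal K$ and a constant $C$ with the following property. If the kernel of $F$ lies in this neighbourhood and $0<\tau<1$, then with probability at least $1-C\tau^A$ every holomorphic function $F'$ with $|F'-F|\le\tau$ on $B(0,3)$ is $\tau$-open.
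\end{proposition}

\begin{proof}
Let $N$ be an integer to be chosen later, and put $a=2+\log(1/\tau)$. The mean value inequality and Jensen's inequality give $\mathbb E\exp(c\sup_{B(0,3)}|F|^2)\le C$ for some $c>0$, uniformly near $\mathcal K$. So outside an event of probability $O(\tau^A)$ we have $|F|\le a-1$, and hence $|F'|\le a$, on $B(0,3)$.

Suppose that such an $F'$ is not $\tau$-open. There are then $K$, $x$, $\lambda$ and a number $\zeta$ with $|\zeta-\lambda(x)|\le\tau$, such that $\lambda-\zeta$ has no zero on $K\cap\bar B(x,1)$. Observation \ref{maximum}, applied to $1/(\lambda-\zeta)$, provides points $y_1,\dots,y_N\in K$ with
$$|y_i-x|=\frac{i}{2N},\qquad|\lambda(y_i)-\zeta|\le\tau .$$
The trajectory of $\xi_{F'/a}$ starting at $y_i$ stays in $K\cap\bar B(x,1)$ for complex times $|t|<t_0$, where $t_0$ depends only on $\omega$. On this disc $\log(2/|\lambda-\zeta|)$ is positive and harmonic. By Harnack's inequality $|\lambda-\zeta|\le2\tau^{1/3}$ for $|t|\le t_0/2$. The Cauchy estimates give $(\xi_{F'/a}^{\,j}\lambda)(y_i)=O(\tau^{1/3})$ for $1\le j\le4n$.

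We now use the \L ojasiewicz inequality \cite[Corollary 2.6.7]{BCR}. For bounded jets and $\lambda$ of norm one, it bounds the distance to $\Sigma$ by a constant times a positive power of the size of the left-hand sides of (\ref{degenerate}). So there is an exponent $\vartheta\in(0,1)$, independent of $N$, such that
\begin{equation}\label{near}
\dist(j_{y_i}F,\Sigma)\le Ca\eta\quad(1\le i\le N),\qquad\text{where }\eta=\tau^\vartheta .
\end{equation}

The possible configurations $(y_1,\dots,y_N)$ form a compact set of $N$-tuples of distinct points. It is parametrized by a ball and $N$ spheres, so it has an $\eta$-net with $O(\eta^{-4n-N(4n-1)})$ elements. After increasing $C$, the inequalities (\ref{near}) hold for a configuration in this net. For each configuration the joint density of the jets $j_{y_i}F$ is bounded, and by compactness the bound is uniform in the configuration and in a neighbourhood of $\mathcal K$.

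In a fixed ball, the $\eta$-neighbourhood of a real algebraic set of codimension $s$ has volume $O(\eta^s)$ \cite{Wo}. By Lemma \ref{codim} and homogeneity, the jets of norm $O(a)$ within $Ca\eta$ of $\Sigma$ thus have volume $O(a^{2\dim J}\eta^{4n})$. Summing over the net, we bound the probability of (\ref{near}) by $O(a^{2N\dim J}\eta^{N-4n})$. It remains to choose $N$ with $\vartheta(N-4n)>A$.
\end{proof}

\begin{lemma}\label{smooth}
Let $F$ be an entire Gaussian function with non-degenerate kernel. Almost surely $dF\ne0$ on $\{F=0\}$, and no leaf of $Z(F)$ lies in an affine hyperplane.
\end{lemma}

\begin{proof}
Otherwise some jet $j_yF$ lies in $\Sigma$ and has zero constant term. Such jets have complex codimension at least $2n+1$. Restrict $y$ to a ball and fix a bound for $|F|$ on a larger ball. Using an $\eta$-net as above, we see that the probability is $O(\eta^{-4n}\eta^{4n+2})$ for every $\eta$, and so it is zero.
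\end{proof}

We apply this to the Bargmann--Fock function
$$f(w)=\sum_\alpha a_\alpha\frac{w^\alpha}{\sqrt{\alpha!}},$$
whose kernel is $e^{\langle w,v\rangle}$. Its law is invariant under the operators
$$(T_zF)(w)=F(z+w)\,e^{-\langle w,z\rangle-|z|^2/2}.$$
Write $f=w_1b(w)+f_0(w')$. The Gaussian functions $b$ and $f_0$ are independent, and $b$ has a non-degenerate kernel. The function $b_z=(1+|z_1|)T_zb$ has the kernel
$$(1+|z_1|)^2\,\frac{1-e^{-s}}{s}\,e^{\langle w,v\rangle},\qquad s=(z_1+w_1)\overline{(z_1+v_1)} .$$
It does not depend on $z'$, and it tends to $e^{\langle w,v\rangle}$ as $z_1\to\infty$. These kernels and their limit therefore form a compact set of non-degenerate kernels.

Let $\Lambda\subset\CC^{2n}$ be a lattice meeting every ball of radius one. We apply Proposition \ref{open} with $A=16n+4$ and the Borel--Cantelli lemma, and obtain

\begin{obs}\label{cantelli}
Almost surely, for all but finitely many $z\in\Lambda$, the function $T_zf$ is $|z|^{-1/4}$-open, and so is every function within $|z|^{-1/4}$ of $b_z$ on $B(0,3)$.
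\end{obs}

Say that a closed set $K$ \emph{spreads} at $x\in K$ if, for every linear form $\lambda$ of norm one, $\lambda(K\cap\bar B(x,1))$ contains the closed disc of radius $\frac12|x|^{-1/4}$ centered at $\lambda(x)$. By Observation \ref{cantelli}, there is almost surely a ball outside which all $f$-invariant sets and all $b$-invariant sets spread at each of their points.

\begin{lemma}\label{steer}
Let $G\subset\{|p|\ge100\}$ be connected. Let $K$ be a closed set which spreads at all points of $K\cap\bar B(p,3|p|^{1/4})$, for every $p\in G$. If $\dist(p,K)\le2|p|^{1/4}$ for one $p\in G$, then this holds for all $p\in G$.
\end{lemma}

\begin{proof}
Suppose that $0<\delta=\dist(p,K)\le3|p|^{1/4}$, and let $x\in K$ be a nearest point. Take $\lambda=\langle\cdot,p-x\rangle/\delta$. There is a point $y\in K$ with $|y-x|\le1$ and $\lambda(y-x)=\frac12|x|^{-1/4}$. Then
$$\delta^2\le|y-p|^2\le\delta^2-\delta|x|^{-1/4}+1,$$
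so $\delta\le|x|^{1/4}\le2|p|^{1/4}$. Thus the continuous function $\dist(p,K)/|p|^{1/4}$ takes no value in $(2,3]$ on $G$.
\end{proof}

Non-empty invariant sets are unbounded. Taking for $G$ the exterior of a large ball, we deduce that almost surely every non-empty $f$-invariant or $b$-invariant set $K$ satisfies
\begin{equation}\label{coarse}
\dist(p,K)\le2|p|^{1/4}\quad\text{for all large }|p| .
\end{equation}

\begin{lemma}\label{hits}
Almost surely $b$ satisfies the hypotheses of Proposition \ref{smoothing}.
\end{lemma}

\begin{proof}
In view of Lemma \ref{smooth}, it is enough to show that every leaf $\ell$ of $Z(b)$ has unbounded intersection with $\Pi$. Let $K$ be the closure of $\ell$, and take $p\in\Pi$ with $r=|p|$ large. By (\ref{coarse}) there is a point of $K$ within $2r^{1/4}$ of $p$. Spreading with $\lambda=w_1$ allows us to move in $K$ by steps of length at most one, each of which either lowers $|w_1|$ by $\frac14r^{-1/4}$ or makes it zero. After at most $8r^{1/2}+1$ steps we reach a point $x\in K\cap\Pi$, without leaving $B(p,r/2)$. The function $w_1$ is not constant on the plaque through $x$, and this plaque is a limit of plaques of $\ell$. By Hurwitz's theorem $\ell$ meets $\Pi$ near $x$.
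\end{proof}

To approach the smoothing of Section 3 we shall have to make $f_0$ very small on a very large set. It is therefore important that the ball in the next lemma does not depend on $f_0$. Put $\|h\|=\sup|h(w')|e^{-|w'|^2}$.

\begin{lemma}\label{target}
For almost every $b$ there is a closed ball $C$, disjoint from $\Pi$, with the following property. For almost every $f_0$ with $\|f_0\|\le1$, every non-empty $f$-invariant set meets $C$.
\end{lemma}

\begin{proof}
Let $G$ be the ray $\{(t,0):t\ge R\}$. Let $z\in\Lambda$ be within $3t^{1/4}+1$ of a point $(t,0)\in G$, and suppose $\|f_0\|\le1$. For large $R$, the function $(1+|z_1|)T_z(f/w_1)$ is holomorphic on $B(0,3)$ and differs there from $b_z$ by at most
$$(1+|z|)\exp\big((3t^{1/4}+4)^2+3|z|-|z|^2/2\big)\le|z|^{-1/4}.$$
By Observation \ref{cantelli} this function is $|z|^{-1/4}$-open, provided that $R$ is large in terms of $b$ alone. So Lemma \ref{steer} applies to $G$ and to any non-empty $f$-invariant set $K$. By Fubini's theorem, for almost every $b$ the estimate (\ref{coarse}) holds for almost every $f_0$. It gives the inequality of Lemma \ref{steer} far out on the ray, and hence also at its endpoint. We take $C=\bar B((R,0),2R^{1/4})$.
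\end{proof}

We come to the main result of this section.

\begin{proposition}\label{flat}
Almost surely all zeros of $f$ are rich.
\end{proposition}

\begin{proof}
The set $\mathcal E$ of entire functions all of whose zeros are rich is a $G_\delta$-set by Lemma \ref{stable}. We first show that it has positive probability.

Fix $b$ as in Lemmas \ref{hits} and \ref{target}, with its ball $C$. Proposition \ref{smoothing} gives a polynomial $h=-\eps g$ with $\|h\|<1/2$ such that all zeros of $w_1b+h$ in $C$ are rich. By Lemma \ref{stable} there is $\beta\in(0,1/2)$ such that the same holds for $w_1b+f_0$ whenever $\|f_0-h\|<\beta$. This last event has positive probability. Indeed $\|(w')^\alpha\|/\sqrt{\alpha!}\le2^{-|\alpha|/2}$, so the expected norm of the tail of the series $f_0$ tends to zero, while the finitely many other coefficients are independent of the tail and have a positive density.

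On this event $\|f_0\|\le1$. By Lemma \ref{smooth} and Fubini's theorem we may assume that $df\ne0$ on $\{f=0\}$. The zeros of $f$ which are not rich then form an $f$-invariant set disjoint from $C$, and by Lemma \ref{target} this set is empty. Integrating over $b$, we get $\mathbb P(\mathcal E)>0$.

The set $\mathcal E$ is invariant under the operators $T_z$. The covariance of $T_zf(w)$ and $f(v)$ is $\exp(\langle z+w,v\rangle-\langle w,z\rangle-|z|^2/2)$, which tends to $0$ as $z\to\infty$. So the law of the pair $(f,T_zf)$ converges weakly to the product law. As the marginals are fixed, the convergence holds on products of Borel sets. Hence $\mathbb P(\mathcal E)=\mathbb P(\mathcal E)^2$, and $\mathbb P(\mathcal E)=1$.
\end{proof}

\section{Conclusion by rescaling}

Let $s$ be a standard Gaussian element of $H^0(X,L^k)$. Its divisor $D$ is distributed according to the Fubini--Study measure, and for large $k$ it is almost surely smooth.

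Cover $X$ by finitely many relatively compact subsets of holomorphic Darboux charts on which $L$ is trivial. By translation we get, for each $z\in X$, a chart $\phi_z$ centered at $z$ in which $\omega$ is the standard constant form. Multiplying the trivialization by the exponential of a quadratic polynomial, we get a frame $e_z$ of $L$ with $|e_z|^2=\exp(-Q_z(w,w)+O(|w|^3))$. The $Q_z$ lie in a compact set of positive Hermitian forms. Put
$$F_{k,z}(w)=c_k\,(s/e_z^k)\big(\phi_z(w/\sqrt k)\big).$$
We use the near-diagonal asymptotics of the Bergman kernel (\cite[Theorem 3.1]{BSZ}, \cite[Section 4.2]{MM}) in the following form: \emph{for suitable constants $c_k>0$, the kernel of $F_{k,z}$ converges to $\exp Q_z(w,v)$, locally uniformly in $(w,v)$ and uniformly in $z$.}

Fix a point $x_0\in X$, and let $d_k$ be the K\"ahler distance multiplied by $\sqrt k$.

\begin{lemma}\label{descent}
For every $\beta>0$ there is $R$ such that for all large $k$, with probability at least $1-\beta$, every non-empty closed union of leaves $K\subset D$ meets the ball $\{d_k(x_0,\cdot)\le R\}$.
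\end{lemma}

\begin{proof}
Choose a maximal $c$-separated set $\Lambda_k\subset(X,d_k)$. We take the constant $c<1$ so small that the $d_k$-ball of radius $c$ around $z$ lies in the unit ball of the rescaled chart at $z$. For $r\ge1$, a ball of radius $r$ contains $O(r^{4n})$ points of $\Lambda_k$. For large $k$, Proposition \ref{open} applies to all the $F_{k,z}$ with one constant. Take $A=16n+4$. Then with probability $1-O(1/R)$, the function $F_{k,z}$ is $d_k(x_0,z)^{-1/4}$-open for every $z\in\Lambda_k$ with $d_k(x_0,z)\ge R-1$.

Assume this. Let $x\in K$ be a point nearest to $x_0$, and suppose that $r=d_k(x_0,x)>R$. We work in the rescaled chart at a point $z\in\Lambda_k$ within $c$ of $x$. Choose $x_1$ on a minimizing geodesic from $x$ to $x_0$, as far from $x$ as possible but within half the injectivity radius of $X$. Then $d_k(x_1,x)$ is comparable to $r$. In our chart, the function $d_k(x_1,\cdot)$ is smooth on $\bar B(x,1)$, with gradient bounded below and second derivatives $O(1/r)$. By the triangle inequality there is a linear form $\lambda$ of norm one such that
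$$d_k(x_0,y)\le r+c'\operatorname{Re}\lambda(y-x)+O(1/r)\quad\text{for }y\in\bar B(x,1),$$
where $c'$ is bounded below by a positive constant. By openness there is a point $y\in K\cap\bar B(x,1)$ with $\lambda(y-x)=-(r+1)^{-1/4}$. If $R$ is large, then $d_k(x_0,y)<r$, a contradiction.
\end{proof}

Let $U_k\subset|kL|$ be the set of smooth divisors all of whose points are rich. It is open by Lemma \ref{stable}.

\begin{proposition}\label{most}
The measure of $U_k$ tends to $1$.
\end{proposition}

\begin{proof}
Given $\beta>0$, take $R$ as in Lemma \ref{descent}. In the rescaled chart at $x_0$, the ball of that lemma is contained in a ball $\bar B(0,R')$ independent of $k$. For $S>R'$, let $\mathcal U_S$ be the set of holomorphic functions on $B(0,S)$ all of whose zeros in $\bar B(0,R')$ are rich. It is open by Lemma \ref{stable}.

Let $f$ be the Gaussian function with kernel $\exp Q_{x_0}(w,v)$. A linear change of coordinates turns it into the Bargmann--Fock function and keeps $\omega$ constant, so Proposition \ref{flat} applies to it. As we saw in the proof of Lemma \ref{stable}, the richness of a point and of its neighbours involves only a compact part of $Z(f)$. Hence almost surely $f\in\mathcal U_S$ for all large $S$. Fix $S$ with $\mathbb P(f\in\mathcal U_S)>1-\beta$.

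The convergence of the kernels and Montel's theorem imply that $F_{k,x_0}$ converges in law to $f$ on $B(0,S)$. Since $\mathcal U_S$ is open, $\mathbb P(F_{k,x_0}\in\mathcal U_S)>1-\beta$ for large $k$. The points of $D$ which are not rich form a closed union of leaves, and on this event they avoid the ball of Lemma \ref{descent}. So with probability at least $1-2\beta$ there are no such points.
\end{proof}

\medskip

{\it End of proof of Theorem \ref{main}:} Let $D\in U_k$. It is connected, being ample. Every leaf passes through a rich transversal. There, by Proposition \ref{flows}, the flows of polynomial Hamiltonians in $B_{1/2}$ are limits of holonomy maps. This applies in particular to translations.

(i) Let $K$ be the closure of a leaf and let $p\in K$. The leaf of $p$ meets $\psi(B_{1/4})$ for a rich transversal $\psi$, and the translations show that $K\supset\psi(B_{1/2})$. So $K$ is a neighbourhood of $p$. Being open and closed, $K$ is equal to $D$.

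(ii) An invariant Radon measure is also invariant under injective uniform limits of holonomy maps. On the ball $B_{1/4}$ of a rich transversal it is thus invariant under translations, and so it is a multiple of the Liouville measure. Every leaf meets this ball by (i), so the two measures are proportional everywhere. For the last assertion, apply this to the restriction of the Liouville measure to a measurable union of leaves.

(iii) By (i), holonomy maps carry both base points into the ball $B_{1/4}$ of one rich transversal. Composing with translations, we reduce to a germ $\varphi$ fixing $0$. The isotopy $\varphi(tu)/t$, followed by a path in $\mathrm{Sp}(2m,\CC)$, joins $\varphi$ to the identity through symplectic germs fixing $0$. So $\varphi$ is the time-one map of a time-dependent holomorphic Hamiltonian near $0$. Approximate this Hamiltonian by polynomials which are piecewise constant in time. On a fixed small ball, $\varphi$ is then a uniform limit of compositions of flows to which Proposition \ref{flows} applies.

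(iv) Give the leaves the induced K\"ahler metric. The product of their area with the Liouville measure is a smooth volume on $D$. It is stationary for the Brownian motion along the leaves \cite{Ga}, and it is ergodic by (ii) and the positivity of the heat kernel. Almost every leaf has trivial holonomy, because a non-trivial holomorphic map fixes only a null set. For $x,y$ on such a leaf, let $H(x,y)$ be the derivative of the holonomy from $x$ to $y$, acting on the normal spaces of $\F$. The logarithms of the norms of $H(x,y)^{\pm1}$ are bounded by a multiple of the distance in the leaf, so they are integrable over a unit time step. The Lyapunov exponents are therefore defined, and their sum is zero since $H$ is symplectic.

Suppose that the top exponent is zero, so that all the exponents are equal. We use the following theorem of Ledrappier \cite{Le}: if all exponents of a log-integrable linear cocycle $H(x_j,x_{j+1})$ over a stationary ergodic Markov chain $(x_j)$ are equal, there is a measurable family of probability measures $\nu_x$ on the real projectivized fibers with $H(x_0,x_1)_*\nu_{x_0}=\nu_{x_1}$ almost surely. In our case the heat kernel is positive, so on almost every leaf this family agrees almost everywhere with a holonomy invariant one. On a rich transversal the measure $\int\nu_u\,du$ is then invariant under the differentials of holonomy maps, and hence under those of their limits. The translations show that $\nu_u$ is almost everywhere constant on $B_{1/4}$. The flows of quadratic Hamiltonians show that this constant measure is invariant under $\mathrm{Sp}(2m,\CC)$. This is impossible: the compact group $\mathrm{Sp}(m)$ is transitive on the sphere, so the measure would be the round one, which the diagonal matrices do not all preserve. \qed

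\medskip

{\it Proof of Corollary \ref{verygeneral}:} Take $k$ so large that $U_k\ne\emptyset$. Invariance under $\F$ is a constructible condition on the relative Hilbert scheme of the family of smooth members of $|kL|$. So the members containing a non-empty proper invariant subvariety form a countable union of constructible sets. By (i), each of these sets misses the open set $U_k$, and therefore it is not Zariski dense. It remains to note that the Zariski closure of a leaf is invariant, and so is a coisotropic subvariety $W\subset D$, because $T_D^\perp\subset T_W^\perp\subset T_W$ at its smooth points. \qed

\end{document}
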